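\documentclass{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\let\sminus\smallsetminus
\let\ge\geqslant
\let\le\leqslant
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Cp#1{\mathbb P^{#1}}
\def\CU{\mathcal U}
\def\CI{\mathcal I}
\def\CO{\mathcal O}
\def\CE{\mathcal E}
\def\CG{\mathcal G}
\def\fa{\mathfrak a}
\def\bA{\mathbf A}
\def\bD{\mathbf D}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}

\begin{document}

\title{Plane curves with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that an irreducible plane curve of degree~$d$ whose
singularities impose at most $\frac38d^2$ conditions either is of
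quasi-torus type or has finite fundamental group. The degree and the
singularities are arbitrary, and the range reaches beyond Nori's bound
and contains nonabelian finite groups. We also bound the number of
generators of the group when there are fewer than $\frac12d^2$
conditions, and show that the group is finite whenever the conditions
are independent in degree $d-2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and principal results}
Let $C=\{F=0\}\subset\Cp2$ be a reduced complex curve of degree~$d$,
and let $\Pi=\pi_1(\Cp2\sminus C)$. For a singular point~$P$ of~$C$,
denote by~$\tau_P$ the codimension of the equisingular stratum in the
versal deformation of~$P$, and put $\tau=\sum_P\tau_P$. This number
does not exceed the total Milnor number of~$C$ and equals it if all
singularities are simple. For a curve with $\delta$ nodes and $\kappa$
cusps, $\tau=\delta+2\kappa$.

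We say that an irreducible curve~$C$ is of \emph{quasi-torus type} if
there is an identity of nonzero forms
\begin{equation}\label{eq.torus}
f^p+g^q=h^rF^k,\qquad \frac1p+\frac1q+\frac1r\le1,
\end{equation}
where $f$ and~$g$ are coprime and nonconstant and $p,q,r,k$ are
positive integers, cf.~\cite{Kulikov.Alb,CL}. In this case $\Pi$ is
infinite: the pencil $(f^p:g^q)$ maps it onto a finite index subgroup
of the triangle group of type $(p,q,r)$.

Degtyarev's version~\cite{degt.D10} of Oka's conjecture~\cite{EO}
predicts that, for irreducible sextics with simple singularities, a
torus structure is the only cause of an infinite group. The evidence
comes from the classification of sextics via $K3$-surfaces and from
computations with individual curves, such as that of Degtyarev and
Oka~\cite{DO}; Akyol and Degtyarev~\cite{AD} cover all but a few
maximizing sextics. These tools are not available in higher degrees.
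There, the general results are criteria of commutativity: the theorem
of Fulton and Deligne on nodal curves~\cite{Fulton,Deligne} and its
extension by Nori~\cite{Nori}, which for an irreducible curve with
nodes and cusps requires $2\delta+6\kappa<d^2$. We prove that the
alternative expected for sextics holds in every degree, provided that
$\tau$ is not too large.

\begin{theorem}\label{th.main}
Let $C$ be an irreducible curve of degree~$d$ with
$\tau\le\frac38d^2$. Then $\Pi$ is finite if and only if $C$ is not of
quasi-torus type.
\end{theorem}

Theorem~\ref{th.main} is proved in Section~\ref{proof.main}.

For curves with cusps only, Nori's range is $\kappa<\frac16d^2$ and
ours is $\kappa\le\frac3{16}d^2$. Both cases of the alternative occur
in the new range. At one end is Zariski's six cuspidal sextic, with
the group $\Z_2*\Z_3$, and at the other is his three cuspidal quartic,
with a nonabelian group of order~$12$, see~\cite{Zariski}. The theorem
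fails with $\frac9{20}$ in place of $\frac38$, see
Section~\ref{s.examples}; we do not know the best constant. For $d=6$
it applies only if $\tau\le13$, so it does not replace the
computations of~\cite{DO,AD}.

The main step is the following statement. Let
$$
t(d)=\sum_{N\le d}\varphi(N)+\sum_{N\le d/2}\varphi(N),
$$
where $\varphi$ is Euler's function. One has $t(d)>\frac38d^2$, see
Lemma~\ref{lem.t}.

\begin{theorem}\label{th.b1}
Let $C$ be irreducible and $\tau<t(d)$. If $\Pi$ is infinite, then it
has a finite index subgroup with infinite abelianization.
\end{theorem}

Two further results concern the larger range $\tau<\frac12d^2$. Denote
by $\CI\subset\CO_{\Cp2}$ the equisingularity ideal of~$C$. It has
colength~$\tau$, and at simple singular points it is the Tjurina
ideal.

\begin{theorem}\label{th.gen}
If $C$ is irreducible and $\tau<\frac12d^2$, then $\Pi$ is generated
by at most $d/(d-\sqrt{2\tau})$ meridians.
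\end{theorem}

\begin{theorem}\label{th.regular}
If $H^1(\Cp2;\CI(d-2))=0$, then the center of~$\Pi$ has finite index.
If, in addition, $C$ is irreducible, then $\Pi$ is finite.
\end{theorem}

Thus, an irreducible curve can have an infinite group only if its
singularities are in special position. For the Alexander polynomial,
this principle goes back to Zariski and Libgober,
see~\cite{Libgober}. The degree $d-2$ cannot be raised to $d-1$, see
Section~\ref{s.examples}.

\subsection{Contents of the paper}
All proofs rest on the fact that a curve with small~$\tau$ has many
equisingular deformations which are trivial along a given auxiliary
curve. In Section~\ref{S.families} we deduce from it
Theorems~\ref{th.gen} and~\ref{th.regular} and collect two lemmas on
pencils.

The central argument is in Section~\ref{S.degeneration}. We degenerate
the equation of~$C$ to a polynomial of degree at most two in a single
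monomial. If $\Pi$ is infinite, this produces rational curves with at
most three special points on the Shafarevich variety of
Koll\'ar~\cite{Kollar} and Campana~\cite{Campana}, and
Theorem~\ref{th.b1} follows. The idea of extracting rational curves
from a degeneration is borrowed from Mori's bend and break~\cite{Mori}
and from Zalcman's rescaling lemma~\cite{Zalcman}.

In Section~\ref{S.group} we apply the same degeneration to an Albanese
map and prove Theorem~\ref{th.main}. One of the cases is excluded by
the Hodge index theorem on a covering, in the manner of
Nori~\cite{Nori} and Kulikov~\cite{Kulikov.Chisini}.

\section{Equisingular families}\label{S.families}

\subsection{Preliminaries}\label{s.prelim}
Varieties are complex, quasi-projective, and irreducible. \emph{Very
general} means outside a countable union of proper closed subsets.
Denote by~$S_d$ the space of ternary forms of degree~$d$, and let
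$C_G=\{G=0\}$ for $G\in S_d$.

The forms~$G$ such that $C_G$ has the same topological types of
singularities as~$C$ constitute a locally closed subset of~$S_d$. Fix
an irreducible component $V\ni F$ of this set. We use the following
standard facts, see~\cite{GLS}. One has
\begin{equation}\label{eq.dim}
\dim V\ge\binom{d+2}2-\tau.
\end{equation}
If $H^1(\CI(d))=0$, then $V$ is smooth at~$F$, with the tangent space
$H^0(\CI(d))$. Over any complex manifold mapped to~$V$, the complements
$\Cp2\sminus C_G$ form a topologically locally trivial fibration; in
particular, they all have the group~$\Pi$.

By the Zariski--Lefschetz theorem, $\pi_1(\Sigma\sminus C)\to\Pi$ is
onto for any smooth curve~$\Sigma$ transversal to~$C$. Recall also that
a dominant morphism of smooth varieties has image of finite index in
the fundamental group, and that removing a proper analytic subset from
a connected manifold induces an epimorphism.

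If $C$ is irreducible, $\Pi$ is normally generated by a meridian and
its abelianization is finite. By Schur's theorem, a quotient of~$\Pi$
whose center has finite index is then finite.

\subsection{Proof of Theorem~\ref{th.gen}}
Let $j=\lceil d-\sqrt{2\tau}\,\rceil$, so that $j\ge1$ and
$\binom{d-j+2}2>\tau$. Choose a smooth curve $\Sigma=\{s=0\}$ of
degree~$j$ transversal to~$C$. By~\eqref{eq.dim}, the intersection
of~$V$ with the affine space $F+sS_{d-j}$ has positive dimension.
Hence, there is a meromorphic family $F_t\in V$, $0<|t|\ll1$, with a
pole at $t=0$ and with $F_t\equiv F\bmod s$.

Fix a complement to $sS_{i-j}$ in each~$S_i$ and write
$F_t=\sum_{k\le d/j}G_k(t)s^k$, with $G_k(t)$ in the chosen complement
in~$S_{d-kj}$. The term~$G_0$ is constant. For an appropriate rational
$\lambda>0$, all limits $G_k'=\lim_{t\to0}|t|^{k\lambda}G_k(t)$ along
the positive real axis exist, and at least one of them with $k\ge1$ is
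nonzero. Let $m\le d/j$ be the largest index with $G_m'\ne0$. Note that
$G_m'|_\Sigma\ne0$.

Pass to a generic affine chart with coordinates $(x,y)$. Let $\Sigma'$
be obtained from~$\Sigma$ by removing small open discs about the zeros
of~$FG_m'$, the points at infinity, and the critical points of~$x$. The
functions $(x,s)$ identify a tube about~$\Sigma'$ with the product
of~$\Sigma'$ and a disc. After the substitution $s=t^\lambda u$, the
functions~$F_t$ converge on compact subsets of $\Sigma'\times\C$ to
$\sum_{k\le m}G_k'u^k$. Therefore, for $R$ large and then $t>0$ small,
each disc $\{\sigma\}\times\{|u|\le R\}$, $\sigma\in\Sigma'$, contains
exactly $m$ zeros of~$F_t$, counted with multiplicity. None of them is
at the center or on the boundary.

Away from finitely many points~$\sigma$, the zeros are simple and the
punctured discs form a fibration with the section $u=0$. Let
$H\subset\Pi$ be the image of the group of a fiber. It is generated by
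$m\ge1$ meridians and is normalized by the image of the group of the
section. The latter image is~$\Pi$, as $\Sigma$ is transversal
to~$C_{F_t}$. Thus, $H$ is a normal subgroup containing a meridian, and
$H=\Pi$.
\qed

\subsection{Proof of Theorem~\ref{th.regular}}
Choose two lines $L_1$, $L_2$ transversal to~$C$ and meeting at a point
$o\notin C$, and let $Q=L_1\cup L_2$. The hypothesis implies that
$H^1(\CI(d))=0$ and that the restriction
$H^0(\CI(d))\to H^0(\CO_Q(d))$ is onto. Hence, the restriction map
$V\to H^0(\CO_Q(d))$ is dominant. Let $M\subset H^0(\CO_Q(d))$ be the
set of sections which have $d$ distinct zeros on each line and do not
vanish at~$o$, and let $V^\circ$ be its preimage in the smooth locus
of~$V$. The image of $\pi_1(V^\circ)$ in $\pi_1(M)$ has finite index.

Put $\Pi_i=\pi_1(L_i\sminus C,o)$. The group $\pi_1(M)$ acts
on~$\Pi_1$ and~$\Pi_2$, the group $\pi_1(V^\circ)$ acts on~$\Pi$, and
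these actions agree under the two epimorphisms $\Pi_i\to\Pi$.

Given a loop $\gamma\in\Pi_1$, there is a loop $g_t\in SL(2,\C)$ based
at the identity and such that $g_t(o)=\gamma(t)$, since the stabilizer
of~$o$ is connected. Take $F|_{L_1}\circ g_t$, rescaled to keep its
value at~$o$ constant, on the first line, and take $F|_{L_2}$ on the
second. This loop in~$M$ acts on~$\Pi_1$ as conjugation
by~$\gamma^{\pm1}$ and acts trivially on~$\Pi_2$.

It follows that, for all $\gamma$ in a finite index subgroup
of~$\Pi_1$, this pair of automorphisms is induced by a loop
in~$V^\circ$. Such a loop acts on~$\Pi$ both as conjugation
by~$\gamma^{\pm1}$ and trivially. Hence, the image of~$\gamma$ in~$\Pi$
is central.
\qed

\subsection{Pencils}
From now on, $C$ is irreducible and $U=\Cp2\sminus C$. Arguments of the
following kind are well known, cf.~\cite{Kulikov.Alb,CL,Catanese}.

\begin{lemma}\label{lem.pencil}
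Let $U_0\to U$ be a connected finite Galois covering with a group~$W$.
Assume that $U_0$ admits a nonconstant equivariant morphism to a smooth
$W$-curve~$X$ with infinite fundamental group. Then $C$ is of
quasi-torus type.
\end{lemma}

\begin{proof}
The Stein factorization of $U\to X/W$ is a pencil with irreducible
general member. The quotient~$O$ of~$\Pi$ by the image of the group of
a general fiber is the orbifold group of the pencil,
see~\cite{Catanese}. Here, the order of a point of~$\Cp1$ is the
greatest common divisor of the multiplicities of the components of its
fiber in~$U$, or~$\infty$ if the fiber is empty. The group~$O$ is
infinite, as it maps onto a finite index subgroup of the orbifold group
of~$X/W$.

The curve~$C$ lies in a member of the pencil, since otherwise a general
fiber would carry a meridian and $O$ would be trivial. Write this
member as $h^rF^k$, where $r$ is its order. Since a meridian normally
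generates~$O$, the sphere with the remaining orbifold points is simply
connected. Hence, there are at most two such points, and their orders
are coprime. As $O$ is infinite, there are exactly two, say $f^p$
and~$g^q$, and $1/p+1/q+1/r\le1$. If $r=\infty$, then $h$ is constant
and we can replace $r$ with~$6$.
\end{proof}

\begin{lemma}\label{lem.deform}
Assume that the set of $G\in V$ such that $C_G$ is of quasi-torus type
is not contained in a countable union of proper closed subsets. Then
$C$ is of quasi-torus type.
\end{lemma}

\begin{proof}
For some exponents and degrees, the solutions $(G,f,g,h)$
of~\eqref{eq.torus} dominate~$V$. Hence, there is a holomorphic disc
$\Delta\to V$ centered at~$F$ and a meromorphic family of solutions
over $\Delta\sminus0$. The family~$\CU$ of complements over~$\Delta$ is
homeomorphic to $U\times\Delta$. Over $\Delta\sminus0$, the function
$f^p\!/g^q$ defines a homomorphism from $\Pi\times\Z$ to the infinite
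triangle group~$O$ of type $(p,q,r)$.

The image of~$\Pi$ has finite index in~$O$ and finite abelianization.
Such a subgroup has trivial centralizer: this is clear in the
hyperbolic case, and in the Euclidean case the subgroup contains a
lattice and a nontrivial rotation. Thus, the homomorphism factors
through $\pi_1(\CU)=\Pi$.

A torsion free normal subgroup of finite index in~$O$ gives a compact
curve~$X$ of positive genus, a finite Galois covering of~$\CU$, and an
equivariant meromorphic map from this covering to~$X$. The map is
holomorphic, as $X$ is not rational. Its restriction to the central
fiber has infinite image in $\pi_1(X)$, hence is nonconstant, and
Lemma~\ref{lem.pencil} applies.
\end{proof}

\section{The degeneration}\label{S.degeneration}

\subsection{Statements}
We use the following theorem of Koll\'ar~\cite[Theorem~4.1]{Kollar},
which does not require properness.

\begin{theorem}\label{th.Kollar}
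Let $X$ be a smooth variety and $\pi_1(X)\to G$ an epimorphism. There
is a dense open subset $X^\circ\subset X$ and a smooth morphism
$X^\circ\to Z$, topologically locally trivial and with connected
fibers, which has the following property. A subvariety through a very
general point of~$X^\circ$ is contracted to a point if and only if the
fundamental group of its normalization has finite image in~$G$.
\qed
\end{theorem}

This morphism is called the \emph{Shafarevich map}. The group of its
fiber has finite normal image $N\subset G$, and one obtains an
epimorphism $\theta\colon\pi_1(Z)\to G/N$. By the \emph{group} of a
morphism from a smooth curve to~$Z$ we mean the image under~$\theta$ of
the fundamental group of the curve. The epimorphism~$\theta$ is
\emph{large}: there is a countable union of proper closed subsets
of~$Z$ such that any nonconstant curve whose image is not contained in
this union has infinite group. The points outside this union are called
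\emph{good}.

Assume that $\Pi$ is infinite. Then so is the quotient~$\bar\Pi$
of~$\Pi$ by its center. The fundamental group of the smooth locus
of~$V$ maps to $\Out\Pi$. Take a very general fiber of the
corresponding Shafarevich map, and let~$B$ be its connected finite
covering on which the map to $\Out\Pi$ becomes trivial. We denote
points of~$B$ by the forms that they represent. Let $\CU\to B$ be the
family of complements. The transport of the group of the fiber along
loops in~$\CU$ is by inner automorphisms, and we obtain a homomorphism
$$
\rho\colon\pi_1(\CU)\to\bar\Pi
$$
which extends the projection $\Pi\to\bar\Pi$.

A \emph{target} consists of an infinite quotient~$\Gamma$
of~$\bar\Pi$, a smooth variety~$Z$, a large epimorphism
$\theta\colon\pi_1(Z)\to\Gamma$, and a dominant rational map
$\Phi\colon\CU\dashrightarrow Z$ such that $\theta\Phi_*$ is induced
by~$\rho$. Note that a meridian has nontrivial image in~$\Gamma$. Fix a
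projective compactification $\bar Z\supset Z$. A nonconstant morphism
$\beta\colon\Cp1\to\bar Z$ whose image meets~$Z$ is called \emph{short}
if one of the following holds:
\begin{enumerate}
\item[(i)] the group of~$\beta$ is cyclic;
\item[(ii)] the local monodromy of $\beta^*\theta$ is trivial at all
points other than $0,1,\infty$, and at~$0$ it is the image of a
meridian.
\end{enumerate}

\begin{proposition}\label{prop.short}
If $\tau<t(d)$, then any target admits a dominant morphism
$\Cp1\times T\to\bar Z$, with $T$ smooth, whose restrictions to the
fibers~$\Cp1$ are short curves, all of the same type. The preimages
of~$Z$ in these fibers can be assumed to form a locally trivial
fibration over~$T$.
\end{proposition}

Proposition~\ref{prop.short} is proved in Section~\ref{proof.short}.

\subsection{Two lemmas}

\begin{lemma}\label{lem.line}
Let $G_0\in B$ be very general and $L$ a line transversal to~$C_{G_0}$.
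There is a smooth variety~$B'$ and a morphism $B'\to B$, whose image
contains~$G_0$ and has dimension at least $\binom{d+1}2-\tau$, such
that $G|_L=G_0|_L$ for all $G\in B'$. For each point
$o\in L\sminus C_{G_0}$, the homomorphism~$\rho$ is trivial on
$B'\times\{o\}$.
\end{lemma}

\begin{proof}
In the domain of the Shafarevich map of~$V$, take an irreducible
component through~$G_0$ of the set $\{G\mid G|_L=G_0|_L\}$, and let
$B'$ be its resolution. We have imposed $d+1$ conditions, so that the
dimension bound follows from~\eqref{eq.dim}. Loops in $B'\times\{o\}$
act trivially on $\pi_1(L\sminus C_{G_0},o)$, hence on~$\Pi$.
Therefore, $B'$ is mapped to the fiber of the Shafarevich map and lifts
to~$B$.
\end{proof}

\begin{lemma}\label{lem.ind}
Let $Z$ be a target, $X$ a smooth variety, and
$\Psi\colon X\dashrightarrow\bar Z$ a rational map which is a morphism
to~$Z$ on a dense open subset~$X'$. Assume that $\Psi$ is not regular
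at $x\in X$ and that one of its limit values at~$x$ is a good
point~$z$. Then there is a nonconstant curve through~$z$ whose group is
conjugate to a subgroup of $\theta\Psi_*\pi_1(N\cap X')$, for any small
ball~$N$ about~$x$. If $\dim X=2$, this curve is rational.
\end{lemma}

\begin{proof}
Resolve the indeterminacy by blow-ups with smooth centers. The image
in~$\bar Z$ of the fiber over~$x$ is connected, contains~$z$, and is
not a point. Hence, the fiber contains a curve which is not contracted
and whose image passes through~$z$. Any loop in this curve that is
mapped to~$Z$ can be pushed into $N\cap X'$.
\end{proof}

\subsection{A monomial limit}\label{s.monomial}
Assume that $\tau<t(d)$ and fix a target. Choose a very general point
$(G_0,o)\in\CU$, so that $z=\Phi(G_0,o)$ is defined and good. Choose a
line $L\ni o$ transversal to~$C_{G_0}$, and let~$B'$ be as in
Lemma~\ref{lem.line}. Shrink~$B'$ about a point over~$G_0$ so that
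$\Phi(G,o)\in Z$ is defined for all $G\in B'$. Since $\rho$ is trivial
on $B'\times\{o\}$ and $z$ is good, we have
\begin{equation}\label{eq.z}
\Phi(G,o)=z\quad\text{for all $G\in B'$}.
\end{equation}
Choose affine coordinates $(x,y)$ with the origin~$o$ and with
$L=\{y=0\}$, and divide all forms by the constant $G_0(o)$. In the
affine space of polynomials of degree at most~$d$ with constant
term~$1$, let $\Omega$ be the closure of the set of polynomials
$$
G(\lambda_1x,\lambda_2y),\qquad G\in B',\quad\lambda_1,\lambda_2\in\C^*.
$$

\begin{lemma}\label{lem.monomial}
The set~$\Omega$ contains a polynomial $R(x^py^q)$, where $p\ge0$ and
$q\ge1$ are coprime and $R$ has degree $1$ or~$2$.
\end{lemma}

\begin{proof}
Consider the restriction map $P\mapsto P(x,0)$ on~$\Omega$. At each
point $G_0(\lambda x,\lambda y)$, its fiber has local dimension at
least $\binom{d+1}2-\tau$. Let $\lambda\to0$. By semicontinuity, the
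same bound holds for the fiber $\Omega_0=\{P\mid P(x,0)=1\}$ at the
point~$1$. The monomials $x^iy^j$ with $j\ge1$ span a space of
dimension $\binom{d+1}2$, so that $\Omega_0$ has codimension at
most~$\tau$ at~$1$ in the corresponding affine space.

Exactly $t(d)$ of these monomials satisfy $\gcd(i,j)\le2$. Since
$t(d)>\tau$, there is a polynomial $P\ne1$ in~$\Omega_0$ whose
nonconstant terms involve these monomials only. Let $(p,q)$ be the
primitive vector on an edge of the cone spanned by the exponents
of~$P$. The set~$\Omega$ is closed and invariant under the torus
$(\C^*)^2$. The limit of~$P$ under an appropriate one parameter
subgroup retains exactly the terms on this edge, and it is the required
polynomial.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.short}}\label{proof.short}
We first find a short curve through the point~$z$ of
Section~\ref{s.monomial}. Let $P_0=R(x^py^q)$ be as in
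Lemma~\ref{lem.monomial}. There is a smooth curve~$\Delta$ with a
point~$0$ and a morphism $s\mapsto(G_s,\lambda_1(s),\lambda_2(s))$ from
$\Delta\sminus0$ to $B'\times(\C^*)^2$ such that the polynomials
$P_s=G_s(\lambda_1(s)x,\lambda_2(s)y)$ tend to~$P_0$. Put
$$
X=\{(s,x,y)\in\Delta\times\C^2\mid P_s(x,y)\ne0\},\qquad
X_0=X\cap\{s=0\}.
$$
The obvious morphism $X\sminus X_0\to\CU$ gives a homomorphism
$\sigma\colon\pi_1(X\sminus X_0)\to\Gamma$ and a rational map
$\Psi\colon X\dashrightarrow\bar Z$. By~\eqref{eq.z}, one has
$\Psi(s,0,0)=z$ for $s\ne0$. Hence, $\sigma$ is trivial on the loop
about the irreducible divisor~$X_0$, and it factors through $\pi_1(X)$.

In particular, $\sigma$ is trivial on a small ball~$N$ about the point
$(0,0,0)\in X$. By Lemma~\ref{lem.ind}, the map~$\Psi$ is regular at
this point, since a nonconstant curve through~$z$ cannot have trivial
group. Thus, $\Psi$ restricts to a rational map
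$\psi\colon X_0\dashrightarrow Z$ with $\psi(0,0)=z$, and
$\psi^*\theta$ is the restriction of~$\sigma$.

For small $c\ne0$, the curve $\{x^py^q=c\}$ lies in~$X_0$. It is
isomorphic to~$\C$ or~$\C^*$, and its fundamental group is generated by
a loop in~$N$. Since very general points of~$X_0$ are mapped to good
points, very general curves of this form are contracted by~$\psi$.
Therefore, $\psi=\beta(x^py^q)$ for a morphism
$\beta\colon\Cp1\to\bar Z$ with $\beta(0)=z$.

The function $x^py^q$ is a submersion over~$\C^*$. Hence, the local
monodromy of $\beta^*\theta$ is trivial at each point $c\in\C$ with
$R(c)\ne0$. At a simple root of~$R$, it is the image of a meridian, as
a transversal intersection with $\{P_0=0\}$ persists for $\{P_s=0\}$.
If $\beta$ is nonconstant, then, after a change of the coordinate, it
is short: of type~(ii) if $R$ has two distinct roots, and of type~(i)
otherwise.

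Assume that $\beta$ is constant. Then $R$ has no simple roots, so it
has a double root~$c$. Let $\ell\subset\C^2$ be a general line and
$x_0\in\ell$ a point where $x^py^q=c$. Consider a small bidisc about
$(0,x_0)$ in $\Delta\times\ell$. The fundamental group of its
intersection with~$X$ is generated by two meridians in a nearby fiber
$s=\text{const}$. Their product is the boundary circle, which can be
moved to the fiber $s=0$, where $\Psi$ is constant. Thus, the image of
this group in~$\Gamma$ is cyclic and nontrivial. As it is nontrivial,
the restriction of~$\Psi$ to $\Delta\times\ell$ is not regular at
$(0,x_0)$, where it has the limit value~$z$. Now Lemma~\ref{lem.ind}
gives a short curve of type~(i) through~$z$.

The points~$z$ obtained in this way are not contained in a countable
union of proper closed subsets of~$Z$. On the other hand, the morphisms
$\Cp1\to\bar Z$ whose image meets~$Z$ form countably many smooth
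families over which the sphere, with the preimage of~$Z$ and the points
$0,1,\infty$ marked, is topologically locally trivial. Each of the
conditions (i) and~(ii) is constant in such a family. Hence, one of the
families of short curves is dominant.
\qed

\subsection{Proof of Theorem~\ref{th.b1}}
The group~$\bar\Pi$ is finitely generated and infinite. Hence, it has
an infinite quotient~$\Gamma$ in which every nontrivial normal subgroup
has finite index. As $\Gamma$ has no nontrivial finite normal
subgroups, the Shafarevich map of $\pi_1(\CU)\to\Gamma$ is a
target~$Z$.

Assume first that $\Gamma$ has an infinite abelian subgroup~$N$
normalized by a normal subgroup~$\Gamma_0$ of finite index. The
conjugates of $N\cap\Gamma_0$ are finitely many abelian normal
subgroups of~$\Gamma_0$. By Fitting's theorem, they generate a
nilpotent group. This group is infinite and normal in~$\Gamma$, so it
has finite index, and its abelianization is infinite. In this case we
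are done, and we assume from now on that there is no such~$N$.

Consider the family given by Proposition~\ref{prop.short}. The
group~$H$ of its members is infinite, and it is normal in the
image~$\Gamma_1$ of the group of the total space, which has finite
index in~$\Gamma$. Thus, $H$ is not cyclic and the family is of
type~(ii). The pull-back of~$\theta$ extends to
$(\Cp1\sminus\{0,1,\infty\})\times T$. Therefore, $\Gamma_1=HH'$, where
the image~$H'$ of $\pi_1(T)$ commutes with~$H$. The intersection
$H\cap H'$ is central in~$\Gamma_1$, hence finite, and $\Gamma_1/H'$ is
infinite.

Let $Z_1\to Z$ and $\CU_1\to\CU$ be the coverings defined
by~$\Gamma_1$. The family lifts to~$Z_1$, and the Shafarevich map of
$\pi_1(Z_1)\to\Gamma_1/H'$ contracts the images of very general slices
$\{x\}\times T$. Hence, it maps an open subset of~$Z_1$ onto a
curve~$X$, and $\pi_1(X)$ maps onto an infinite quotient~$\Gamma_2$
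of~$\Gamma_1$. Let $O$ be the quotient of $\pi_1(X)$ by all those
powers of the loops about the punctures that vanish in~$\Gamma_2$. The
rational map $\CU_1\dashrightarrow X$ takes a loop about any divisor
in~$\CU_1$ to such a power. Thus, it induces a homomorphism
$\pi_1(\CU_1)\to O$ compatible with the maps to~$\Gamma_2$.

The preimage of~$\Gamma_1$ in~$\Pi$ has finite index, and its image
in~$O$ is infinite, as it maps onto~$\Gamma_2$. An infinite finitely
generated subgroup of the orbifold group of a curve is virtually a free
group or a surface group. Hence, it has a finite index subgroup with
infinite abelianization.
\qed

\section{The fundamental group}\label{S.group}

In Sections~\ref{s.Albanese}--\ref{s.reflection} we assume that
$\tau\le\frac38d^2$ and that $\Pi$ has a finite index subgroup with
infinite abelianization. We keep the notation $B$, $\CU$, $\rho$.

\subsection{An estimate}

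\begin{lemma}\label{lem.t}
One has $t(d)>\frac38d^2$ for all $d\ge1$.
\end{lemma}

\begin{proof}
For $d\le14$, the values of~$t(d)$ are
$1$, $3$, $5$, $8$, $12$, $16$, $22$, $28$, $34$, $42$, $52$, $58$,
$70$,~$82$. Let $K=\{3,4,5,7,11,19\}$, so that
$1.0697<\sum_K1/k<1.0698$ and $\sum_K1/k^2<0.2451$. We claim that
$\sum_K\lfloor m/k\rfloor\ge m-2$ for all $m\ge0$. If $m\ge28$, the sum
is at least $1.0697(m+1)-6>m-3$. For smaller~$m$, observe that the only
integers from $3$ to~$27$ without a divisor in~$K$ are $13$, $17$,
$23$,~$26$, whereas each of $12$, $15$, $20$,~$21$ has two. Using the
identity $\sum_N\varphi(N)\lfloor n/N\rfloor=\binom{n+1}2$, we obtain
$$
\binom{d+1}2-t(d)=\sum_N\varphi(N)\max\{\lfloor d/N\rfloor-2,0\}
\le\sum_{k\in K}\binom{\lfloor d/k\rfloor+1}2.
$$
Thus, $t(d)\ge0.37745\,d^2-0.0349\,d$, which exceeds $\frac38d^2$ for
$d\ge15$.
\end{proof}

\subsection{The Albanese target}\label{s.Albanese}
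We say that a subvariety \emph{generates} a commutative algebraic group
if the differences of its points do so.

\begin{lemma}\label{lem.A}
There is a finite quotient~$W$ of~$\bar\Pi$, a nontrivial abelian
variety or algebraic torus~$A$ with an affine action of~$W$, and an
equivariant morphism $\phi\colon\CU_0\to A$ from the $W$-covering
of~$\CU$, with the following properties.
\begin{enumerate}
\item The linear action of~$W$ on $\fa=\operatorname{Lie}A$ is faithful
and has no invariant vectors, and $A$ has no proper nontrivial
connected invariant subgroups.
\item The image of each fiber~$U_0$ of $\CU_0\to B$ generates~$A$.
\item Let $\Gamma$ be the group of all lifts of the elements of~$W$ to
affine maps of~$\fa$. The homomorphism $\pi_1(\CU)\to\Gamma$ defined
by~$\phi$ is onto and factors through~$\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption, $\Pi$ has an infinite virtually abelian quotient. By
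Schur's theorem, so does~$\bar\Pi$. Let $\Lambda$ be a normal free
abelian subgroup of finite index in this quotient, and let $W$ be the
factor group. Since the abelianization of~$\Pi$ is finite, $W$ has no
invariants in $\Lambda\otimes\Q$. As $H_1(\CU_0)$ maps onto~$\Lambda$,
the linear action of~$W$ on the semi-abelian Albanese variety
of~$\CU_0$ is nontrivial.

Among the nontrivial equivariant quotients of this variety whose Lie
algebra has no invariant vectors, choose one, $A$, of minimal
dimension. It has no proper nontrivial connected invariant subgroups;
in particular, it is a torus or an abelian variety. The cokernel of
$H_1(U_0;\Q)\to H_1(A;\Q)$ is a quotient of $H_1(B;\Q)$, on which $W$
acts trivially. Hence, this cokernel vanishes, which proves~(2).

Consider the action of $\pi_1(\CU)$ on~$\fa$. The kernel of~$\rho$ acts
by translations and commutes with the image of~$\Pi$. Since there are
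no invariant vectors, it acts trivially. It remains to replace~$A$ with
the isogenous quotient of~$\fa$ by all translations in the image of
$\pi_1(\CU)$, and to replace~$W$ with the group of linear parts.
\end{proof}

Let $Z_0\subset A$ be the closure of $\phi(\CU_0)$. It generates~$A$,
so $W$ acts on it faithfully. Let $Z$ be the quotient by~$W$ of the
open subset of~$Z_0$ where $Z_0$ is smooth and the action is free. A
nonconstant curve in~$A$ has infinite image in $\pi_1(A)$. Hence, $Z$
is a target with the group~$\Gamma$. Denote by $c\subset W$ the
conjugacy class of a meridian. It generates~$W$.

\begin{proposition}\label{prop.cases}
At least one of the following holds:
\begin{enumerate}
\item[(a)] $Z_0$ is a curve;
\item[(b)] $A$ is a torus and $Z_0=A$;
\item[(c)] the elements of~$c$ act on~$\fa$ as complex reflections, and
$A$ is an abelian variety of dimension at least~$2$ or a torus of
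dimension at least~$3$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.t}, Proposition~\ref{prop.short} applies. Assume that
the short curves are of type~(i). The lift of such a curve to~$Z_0$ has
image of rank one in $H_1(A)$, so its closure is a coset of a subtorus
of dimension one. There are countably many subtori, and hence $Z_0$ is
invariant under one of them. The identity component of the group of
translations preserving~$Z_0$ is $W$-invariant, so it is all of~$A$.
This is case~(b).

Assume that the curves are of type~(ii). Let $H\subset W$ be the image
of their group; it contains an element $a\in c$. Let
$X\to\Cp1\sminus\{0,1,\infty\}$ be the corresponding $H$-covering.
After passing to a finite covering of~$T$, we obtain a dominant
$H$-equivariant rational map $X\times T\dashrightarrow Z_0$, with $H$
acting on the first factor. It is a morphism to~$A$. This is automatic
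for an abelian variety; for a torus, the characters have no zeros or
poles because the local monodromy is trivial.

By the theorems of Weil and Rosenlicht, this morphism has the form
$(x,t)\mapsto\beta(x)+\gamma(t)$. Equivariance implies that
$\gamma(T)$ lies in a coset of the identity component~$A_H$ of the
subgroup fixed by the linear parts of~$H$. Since $a\ne1$, one has
$A_H\ne A$. Therefore, the image of the projection
$f\colon Z_0\to A/A_H$ is a curve generating $A/A_H$.

If $\dim A/A_H=1$, then $a$ is a reflection. In this case we have~(c),
unless $\dim A=1$ or $A$ is a torus of dimension~$2$, when (a) or~(b)
holds.

If $\dim A/A_H\ge2$, the normalization~$X'$ of the closure of~$f(Z_0)$
is a hyperbolic curve. By the theorem of de~Franchis, there are only
finitely many nonconstant morphisms $X\to X'$. Hence, for each
$g\in W$, the map $X\times T\to X'$ induced by $f\circ g$ factors
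through one of the two projections. In either case, the foliation
$\ker d(f\circ g)$ on~$Z_0$ is invariant under~$a$. It follows that
$\ker df$ is invariant under all conjugates of~$a$, hence under~$W$.
Then its vectors lie in $\operatorname{Lie}(gA_H)$ for all $g\in W$,
and so they are $W$-invariant. Thus, $\ker df=0$ at a general point,
and $Z_0$ is a curve.
\end{proof}

\subsection{The case of a torus}\label{s.torus}

\begin{lemma}\label{lem.torus}
Case \textup{(b)} of Proposition~\ref{prop.cases} is impossible.
\end{lemma}

\begin{proof}
Take $L$ and~$B'$ as in Lemma~\ref{lem.line}, a general point
$G\in B'$, and a general line~$L'$. Let $Y\to L'$ be the $W$-covering
branched at the $d$ points of $L'\cap C_G$, and let $e$ be the order of
the elements of~$c$. Denote by~$\CE$ the bundle on~$L'$ of equivariant
holomorphic functions from~$Y$ to~$\fa$. If $a\in c$ has the
eigenvalues $\exp(2\pi i\alpha_j)$, $0\le\alpha_j<1$, then
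$\deg\CE=-d\sum_j\alpha_j$. The representation~$\fa$ is real, as $A$ is
a torus, and $a\ne1$. Hence, $\sum_j\alpha_j\ge\frac12$.

Let $x$ be a local coordinate on~$L'$. Near a branch point $x=b$, one
has
$$
\log\phi=v\log(x-b)+\eta\bigl((x-b)^{1/e}\bigr),
$$
where $v\in\fa$ and $\eta$ is holomorphic. The vectors~$v$ at the
various points of~$Y$ form one $W$-orbit. They are nonzero, since
$\phi$ is not constant on~$Y$. Let $\CG\supset\CE$ be the sheaf
generated locally by~$\CE$ and $\partial_x\log\phi$. The quotient
$\CG/\CE$ has length one at each branch point, so that
$\deg\CG\le d/2$.

A first order deformation of the pair consisting of $G\in B$ and the
parametrized line~$L'$ defines a variation of $\log\phi$. Near a branch
point moving with a velocity~$\dot b$, this variation equals
$-\dot b\,\partial_x\log\phi$ plus a section of~$\CE$. Thus, it is a
global section of~$\CG$, and it determines all the
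velocities~$\dot b$. Since $\CU_0\to A$ is dominant, these sections
span the fiber of~$\CG$ at a general point. Therefore, $\CG$ is a sum
of line bundles of nonnegative degrees, and the space of its sections
vanishing at a given point has dimension $\deg\CG\le d/2$.

Let $\Theta\subset S_d$ be the tangent space at~$G$ to the image
of~$B'$, and let $o=L\cap L'$. As $\rho$ is trivial on
$B'\times\{o\}$, the map~$\phi$ is constant on the lifts of this
variety. Hence, the section defined by a vector $\xi\in\Theta$ vanishes
at~$o$. It determines $\xi|_{L'}$, because it determines the motion of
the roots and $\xi(o)=0$. We conclude that the restriction of~$\Theta$
to a general line has dimension at most $n=\lfloor d/2\rfloor$.

The elements of~$\Theta$ vanishing on $j\le n$ general lines restrict
to a further general line as a space of dimension at most $n-j$, since
they vanish at $j$ general points of that line. Hence,
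$\dim\Theta\le\binom{n+1}2$. Lemma~\ref{lem.line} now gives
$$
\tau\ge\binom{d+1}2-\binom{n+1}2\ge\frac38d^2+\frac d4,
$$
which contradicts the assumption.
\end{proof}

\subsection{The case of a reflection group}\label{s.reflection}
For a singular point~$P$ of multiplicity~$m_P$, let
$N_P=\sum_Qm_Q^2$. Here, $Q$ runs over the centers of the blow-ups in
the minimal embedded resolution of~$P$ (for a node, $Q=P$), and $m_Q$
is the multiplicity of the proper transform. By Wall's formula,
see~\cite{Wall,KP,GLS},
$$
\tau_P=\sum_Q\frac{m_Q(m_Q+1)}2-n_P-1,
$$
where $n_P$ is the number of free points among the centers, $P$
included. A free center with $m_Q=1$ is immediately followed by a
satellite center. Hence, $\sum_Qm_Q\ge2n_P+m_P-2$, and
\begin{equation}\label{eq.N}
N_P\le2\tau_P+4-m_P.
\end{equation}

Fix a curve $C_G$, $G\in B$, and let $e$ be the order of the elements
of~$c$. Suppose that we have marked some singular points at which the
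germ of $(\Cp2,C_G)$ is the quotient of $(\C^2,\text{mirrors})$ by a
finite reflection group~$W_P$, all mirrors having stabilizers of
order~$e$. Let $k_P$ be the number of mirrors. Put
$$
q_P=e^2k_P(k_P-1)/|W_P|
$$
at the marked points and $q_P=N_P$ at the others. We will use the
following values:
\begin{itemize}
\item for a node and any~$e$, one has $q_P=2$;
\item for a cusp and $e=2,3,4$, one has $(|W_P|,k_P)=(6,3)$, $(24,4)$,
$(96,6)$, respectively, so that $q_P=4$, $\frac92$,~$5$;
\item for $\bA_n$ and $e=2$, the group is dihedral of order $2n+2$, and
$q_P=2n$;
\item for $\bD_4$ and $e=2$, one has $(|W_P|,k_P)=(16,6)$ and
$q_P=\frac{15}2$.
\end{itemize}

Let $S\to\Cp2$ be the minimal embedded resolution of the unmarked
points, $\tilde C\subset S$ the proper transform of~$C_G$, and
$Y\to S$ the normal $W$-covering. The surface~$Y$ has quotient
singularities only. The pull-back of~$\tilde C$ is
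$e\sum_{a\in c}R_a$, where $R_a$ is the sum of the components about
which the monodromy is~$a$. The element~$a$ fixes~$R_a$ pointwise.

Distinct curves~$R_a$ can meet only over the marked points. Over such a
point~$P$, each germ of~$Y$ has the form $\C^2\!/N$ for a normal
subgroup $N\subset W_P$ which contains no reflections. There are
$|W||N|/|W_P|$ germs, and each of them contributes at most
$k_P(k_P-1)/|N|$ to the sum $\sum_{a\ne b}R_a\cdot R_b$. On the other
hand, $(\sum_aR_a)^2=|W|\tilde C^2\!/e^2$. Since all~$R_a$ have the
same self-intersection,
\begin{equation}\label{eq.R}
R_a^2\ge\frac{|W|}{e^2|c|}\Bigl(d^2-\sum_Pq_P\Bigr).
\end{equation}

\begin{lemma}\label{lem.reflection}
In case \textup{(c)} of Proposition~\ref{prop.cases}, the image in~$A$
of each fiber~$U_0$ is a curve.
\end{lemma}

\begin{proof}
The group~$W$ is generated by a single class of reflections and has no
invariant vectors. Hence, it is an irreducible reflection group.

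Assume that $A$ is a torus. Then $e=2$ and $W$ is a Weyl group of rank
at least~$3$ with a single class of reflections, so that $|c|\ge6$.
Mark all points of types $\bA_n$ and~$\bD_4$. Any other singular point
has $m_P\ge3$ and $\tau_P\ge5$. By~\eqref{eq.N}, one has
$q_P\le\frac{11}5\tau_P$ for all~$P$, and thus
$\sum_Pq_P\le\frac{33}{40}d^2$. The pull-back~$h$ of a line to~$Y$
satisfies $h^2=|W|$ and $h\cdot R_a=|W|d/(e|c|)$. The Hodge index
theorem and~\eqref{eq.R} give $d^2-\sum_Pq_P\le d^2\!/|c|$. Hence,
$\frac7{40}\le\frac16$, which is false.

Thus, $A$ is an abelian variety. For $a\in c$, let $E_a$ be the
elliptic curve obtained by dividing~$A$ by the identity component of
the subgroup fixed by the linear part of~$a$. The element~$a$ acts
on~$E_a$ with a linear part of order~$e$, so that
$e\in\{2,3,4,6\}$. By the classification of Shephard and
Todd~\cite{ST}, in an irreducible group of rank at least~$2$,
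reflections of order~$6$ occur only as diagonal elements of an
imprimitive group, and they do not generate it. Hence, $e\le4$.

Mark all nodes and cusps. At these points, $q_P<\frac83\tau_P$. At the
other points $\tau_P\ge3$, and \eqref{eq.N} gives
$q_P\le2\tau_P+2\le\frac83\tau_P$. By~\eqref{eq.R}, we have
$R_a^2\ge0$, with strict inequality if there is a node or a cusp.

Since the singularities of~$Y$ are rational, $\phi$ extends to a
morphism $Y\to A$. The composite $f_a\colon Y\to E_a$ is nonconstant by
Lemma~\ref{lem.A}(2). It maps~$R_a$ to the finite set of fixed points
of~$a$. By Zariski's lemma, $R_a^2\le0$, and in the case of equality
$R_a$ is supported on full fibers of the Stein factorization of~$f_a$.

Therefore, $R_a^2=0$ and there are no marked points. The curves~$R_a$
are then pairwise disjoint, so all morphisms~$f_a$ define the same
fibration of~$Y$. The homomorphism $A\to\prod_aE_a$ has finite kernel,
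and hence the image of~$Y$ in~$A$ is a curve.
\end{proof}

\subsection{Proof of Theorem~\ref{th.main}}\label{proof.main}
We have seen that a curve of quasi-torus type has infinite group.
Conversely, let $\tau\le\frac38d^2$ and let $\Pi$ be infinite. By
Lemma~\ref{lem.t} and Theorem~\ref{th.b1}, the assumptions of
Sections~\ref{s.Albanese}--\ref{s.reflection} are satisfied.
Proposition~\ref{prop.cases} and Lemmas~\ref{lem.torus}
and~\ref{lem.reflection} show that each fiber~$U_0$ is mapped to a
curve in~$A$. The normalization of the closure of this curve has
infinite fundamental group. By Lemma~\ref{lem.pencil}, all
curves~$C_G$, $G\in B$, are of quasi-torus type. Since $B$ covers a
very general fiber of the Shafarevich map of~$V$,
Lemma~\ref{lem.deform} applies, and $C$ is of quasi-torus type as well.
\qed

\subsection{Examples}\label{s.examples}

\begin{remark}
The part of the range of Theorem~\ref{th.main} beyond Nori's bound is
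well populated by nonabelian groups. Consider a cubic polynomial in one
variable whose coefficients are general forms of degrees $k$, $k+l$,
$k+2l$, $k+3l$, where $k,l\ge0$ and $k+l>0$. Its discriminant is an
irreducible curve of degree $d=4k+6l$ with $\kappa=3(k+l)(k+2l)$ cusps
and no other singularities, and its group maps onto the symmetric group
of degree~$3$, see~\cite{Miranda}. The ratios $\kappa/d^2$ are dense in
$[\frac16,\frac3{16}]$.
\end{remark}

\begin{remark}
The branch curve of a generic projection of a smooth quintic surface
in~$\Cp3$ has $d=20$ and $\delta=\kappa=60$, so that
$\tau=\frac9{20}d^2$. By Moishezon's theorem~\cite{Moishezon}, $\Pi$ is
the braid group~$\mathbb B_5$ modulo its center, and it is infinite.
The curve is not of quasi-torus type, since any homomorphism
from~$\mathbb B_5$ to an infinite triangle group has cyclic image.
Indeed, in the Euclidean case, the triangle group is solvable and the
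commutator subgroup of~$\mathbb B_5$ is perfect. In the hyperbolic
case, commutation is transitive on nontrivial elements, and the
commutation graph of the Artin generators is connected.
\end{remark}

\begin{remark}
For Zariski's sextic $f^2+g^3=0$, where $\deg f=3$ and $\deg g=2$, the
ideal $\CI=(f,g^2)$ is a complete intersection of type $(3,4)$. Hence,
$H^1(\CI(d-1))=0$, whereas $\Pi$ is infinite. Thus, the degree $d-2$ in
Theorem~\ref{th.regular} is the best possible.
\end{remark}

\end{document}
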